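\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Top}{\mathrm{Top}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{clm}[prop]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Diffeomorphism type and volume]{Diffeomorphism type and volume of non-positively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\geq 4$ the complete $n$-manifolds with sectional curvature in $[-1,0)$ and volume at most $v$ fall into at most $v^{cv}$ diffeomorphism types, where $c=c(n)$. This is sharp up to the value of $c$. It settles the four-dimensional case of Fukaya's finiteness theorem of 1984, where only finiteness of homotopy types was known for open manifolds, and it determines the growth in $v$ asked about by Belegradek. The same bound holds for curvature in $[-1,0]$, provided that the parallel set of every short closed geodesic stays near a flat of codimension at least three. With codimension two in place of three, even finiteness fails.
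\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and the main results}

This paper is about the number of smooth manifolds which carry a negatively curved metric of a given size. The dimension $n$ is fixed, the sectional curvature $K$ is normalized by $K\geq -1$, and the size is measured by the volume. Riemannian manifolds are always smooth, connected and complete.

Gromov \cite{Gr} proved that for $n\geq 4$ the closed $n$-manifolds with $-1\leq K<0$ and volume at most $v$ have finitely many diffeomorphism types. Fukaya \cite{Fu} extended this to open manifolds, and to manifolds with $-1\leq K\leq 0$ whose universal cover satisfies the visibility axiom, provided that $n\geq 5$. Two problems were left open. Both are recorded in Belegradek's survey \cite[Section 16]{Bel}.
\begin{itemize}
\item Does Fukaya's theorem hold for $n=4$? Here he obtained only finiteness of homotopy types. His proof uses the weak $h$-cobordism theorem, which is not available for cobordisms between $3$-manifolds.
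\item How does the number of diffeomorphism types grow with $n$ and $v$ (\cite[Question 16.4]{Bel})?
\end{itemize}
We answer the first question, and we determine the growth in $v$ for every $n\geq 4$. The proof works for a larger class of manifolds.

\begin{defn}\label{admissible}
Let $\delta>0$. A Riemannian $n$-manifold of finite volume with $-1\leq K\leq 0$ is {\bf $\delta$-admissible} if the following holds. Whenever a line in the universal cover projects to a closed geodesic of length $<\delta$, the union of all lines parallel to it lies within bounded distance of a flat of dimension at most $n-3$.
\end{defn}

If $K<0$, this union is the line itself. Under the visibility axiom there are no flat half-planes, so it stays within bounded distance of the line. Hence for $n\geq 4$ the manifolds of Gromov and Fukaya are $\delta$-admissible for every $\delta$. The definition puts no condition on parabolic isometries or on long closed geodesics.

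\begin{thm}\label{main}
For every $n\geq 4$ and $\delta>0$ there is a constant $c=c(n,\delta)$ such that, for all $v\geq 2$, the $\delta$-admissible $n$-manifolds of volume at most $v$ fall into at most $v^{cv}$ diffeomorphism types.
\end{thm}

\begin{rem}
If $n-3$ is replaced by $n-2$ in Definition \ref{admissible}, there are infinitely many homotopy types of bounded volume. See paragraph \ref{sharp}.
\end{rem}

\subsection{Finiteness in dimension four}
The case $n=4$ of Theorem \ref{main} completes Fukaya's theorem.

\begin{cor}\label{four}
For every $v$, only finitely many smooth $4$-manifolds, open or closed, admit a complete metric of volume at most $v$ such that either $-1\leq K<0$, or $-1\leq K\leq 0$ and the universal cover is a visibility manifold.
\end{cor}

\subsection{The growth of the number of diffeomorphism types}
Let $\mathcal{D}_n(v)$ be the number of diffeomorphism types of $n$-manifolds which admit a metric as in Corollary \ref{four}.

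\begin{cor}\label{growth}
For every $n\geq 4$ there are $c_n>a_n>0$ such that
$$
 a_n\, v\log v\leq\log\mathcal{D}_n(v)\leq c_n\, v\log v
$$
for all large $v$. The same holds if only open manifolds, or only closed manifolds, are counted.
\end{cor}

The upper bound is Theorem \ref{main}. The lower bound is known. By Burger, Gelander, Lubotzky and Mozes \cite{BGLM} and Gelander and Levit \cite{GL}, for large $v$ there are at least $v^{a_nv}$ pairwise non-isometric closed hyperbolic $n$-manifolds of volume at most $v$, and as many open ones. By Mostow--Prasad rigidity no two of them are diffeomorphic. We do not determine how the best constants depend on $n$.

\medskip

Here is an outline of the proof. We cut out of $M$ a compact piece $T$ whose injectivity radius is bounded below, and whose complement consists of cusps and of tubes around closed flat submanifolds. A net in $T$, decorated with a bounded amount of data at each point, gives a code with at most $v^{cv}$ possible values. If $M$ and $M'$ have the same code, then $T$ embeds almost isometrically in $M'$. The main point is to identify the complement of its image. The boundary of the image is separated from that of the corresponding piece $T'\subset M'$ by a cobordism. This need not be a thin collar, because without pinching the injectivity radius may vary arbitrarily slowly.

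We treat cusps and tubes differently. For the cusps we cut at several depths, so that the pieces of $M$ and $M'$ interlace. The cobordism is then invertible, and it disappears when an open collar is attached. This is not enough for the tubes, which have to be filled in again. There we put the increments of the distance to the core into the code. The radial vector fields of $M$ and $M'$ then make an acute angle, and the cobordism is a product. Neither argument uses an $h$-cobordism theorem. It remains to observe that each tube can be glued back in boundedly many ways.

\medskip

The closest earlier count is due to Bader, Gelander and Sauer \cite{BaGS}. For manifolds whose curvature lies in a closed subinterval of $[-1,0)$ they obtained the bound $v^{cv}$ for homotopy types when $n\geq 4$, and for homeomorphism types when $n\geq 5$. For closed manifolds of dimension $n\geq 5$ in their class, one can also pass from there to diffeomorphism types by smoothing theory. That route rests on the topological rigidity of $M$ and is not available for $n=4$. Indeed, a recent preprint \cite{OA} constructs closed aspherical topological $4$-manifolds with the same hyperbolic fundamental group which are not homeomorphic. For closed manifolds of non-positive curvature, Qian and Zhang \cite{QZ} have recently proved finiteness theorems under a diameter bound, and estimates of the diameter by the volume.

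Several of our tools are borrowed. Counting by means of a net in the thick part, after removing a neighborhood of submanifolds of codimension at least three, is the method of \cite{BGLM} and of Gelander \cite{Ge}. The function $f$ of Section \ref{central}, and the use of nilpotency and convexity to exclude its critical points, follow Gromov and Schroeder \cite{BGS}. Producing a diffeomorphism from finite data goes back to Cheeger \cite{Ch}, and we do it with centers of mass as in \cite{Ka, Pe}. The infinite repetition in Lemma \ref{swindle} is due to Stallings \cite{St}.

\section{Notation and background}\label{background}

General references for this section are \cite{BGS} and \cite{BH}. We fix $n\geq 4$ and $\delta>0$. A {\bf constant} is a number which depends only on $n$ and $\delta$. Throughout, $M=\Gamma\backslash X$ is a $\delta$-admissible $n$-manifold with universal cover $X$. The group $\Gamma$ is torsion-free. We write $B(x,R)$ for a closed ball. By volume comparison, the cardinality of a $t$-separated subset of an $R$-ball in $X$ or in $M$ is bounded in terms of $n$, $t$ and $R$.

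For $\gamma\in\Gamma\setminus\{1\}$ the {\bf displacement function} $d_\gamma(x)=d(x,\gamma x)$ is smooth and convex. The element $\gamma$ is {\bf hyperbolic} if $d_\gamma$ attains its infimum, and {\bf parabolic} otherwise. A hyperbolic element translates a line, called an axis, by $\min d_\gamma$. Any two of its axes are parallel. We put
$$
 \iota(x)=\min_{\gamma\neq 1}d_\gamma(x).
$$
This is twice the injectivity radius of $M$ at the image of $x$. We regard $\Gamma$-invariant functions on $X$ as functions on $M$. Since the volume is finite, $\{\iota\geq t\}$ is compact in $M$ for every $t>0$.

The nearest point projection $\pi_C$ to a closed convex set $C\subset X$ is $1$-Lipschitz. Therefore
\begin{equation}\label{projection}
 d_\gamma(\pi_Cx)\leq d_\gamma(x)\qquad\text{whenever }\gamma C=C.
\end{equation}

A {\bf flat} is a complete totally geodesic submanifold isometric to $\BR^k$, $k\geq 1$. Two flats are {\bf parallel} if their Hausdorff distance is finite. The union of all flats parallel to a given one is closed and convex, and splits as $C\times\BR^k$, the flats in question being the sets $\{c\}\times\BR^k$. A line which stays within bounded distance of a flat is parallel to a line in that flat. The distance $r$ to a flat is smooth outside the flat, and $K\geq -1$ gives
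\begin{equation}\label{hessian}
 \Hess r\leq\coth r .
\end{equation}

We use Bieberbach's theorems in the following form (see \cite[Chapter 3]{Wo}). A discrete group of Euclidean isometries acts cocompactly on some invariant affine subspace. In each dimension there are finitely many closed flat manifolds up to diffeomorphism, and their holonomy groups have bounded order.

\begin{thm}[{\bf The Margulis lemma}, {\cite[\S\S 8--9]{BGS}}]
There are $\epsilon_n>0$ and an integer $J$, depending only on $n$, such that for every $x\in X$, every subgroup of $\langle\gamma\in\Gamma: d_\gamma(x)<\epsilon_n\rangle$ has a normal nilpotent subgroup of index at most $J$.
\end{thm}

We fix
$$
 \epsilon=\min\{\delta,\epsilon_n,1/(2J)\},\qquad
 \Delta_x=\langle\gamma\in\Gamma: d_\gamma(x)<\epsilon\rangle .
$$
A finitely generated nilpotent subgroup of $\Gamma$ is torsion-free of cohomological dimension at most $n$. So its Hirsch length, and hence its nilpotency class, is at most $n$.

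\section{Central elements with small displacement}\label{central}

Fix a smooth function $g:(0,\infty)\to[0,\infty)$ such that $g=0$ on $[\epsilon,\infty)$, $g'<0$ on $(0,\epsilon)$, and $g(t)\to\infty$ as $t\to 0$. Define
$$
 f(x)=\sum_{\gamma\in\Gamma\setminus\{1\}}g\big(d_\gamma(x)\big).
$$
The sum is locally finite, so $f$ is smooth and $\Gamma$-invariant. Clearly $f\geq g\circ\iota$. Conversely, if $\iota(x)\geq t$ then the orbit of $x$ is $t$-separated, so the sum has boundedly many non-zero terms, each at most $g(t)$. Thus upper bounds for $f$ and positive lower bounds for $\iota$ are equivalent, uniformly in $M$. In particular $f$ is proper on $M$.

\begin{lem}[{\bf A power close to the identity}]\label{power}
For $R,\eta>0$ there is an integer $m=m(n,R,\eta)$ with the following property. If $\alpha\in\Gamma$ and $d_\alpha(x)\leq 1/m$, then $d_{\alpha^k}\leq\eta$ on $B(x,R)$ for some $1\leq k\leq m$.
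\end{lem}

\begin{proof}
Choose maximal $\eta/4$-separated sets $Y_0\subset B(x,R)$ and $Y_1\subset B(x,R+1)$. Both have at most $p=p(n,R,\eta)$ elements. Put $m=p^p$. For $0\leq j\leq m$ we have $\alpha^jB(x,R)\subset B(x,R+1)$, so $\alpha^j|_{Y_0}$ is within $\eta/4$ of some map $Y_0\to Y_1$. Two exponents $i<j$ give the same map. Then $d(\alpha^iy,\alpha^jy)$ is at most $\eta/2$ on $Y_0$, and at most $\eta$ on $B(x,R)$. Take $k=j-i$.
\end{proof}

\begin{cor}\label{plus}
For every $b>0$ there is $b^+\geq b$, depending only on $n$, $\delta$ and $b$, such that $f(x)\leq b$ and $d(x,y)\leq 1$ imply $f(y)\leq b^+$.
\end{cor}

\begin{proof}
Choose $\eta$ with $g(\eta)>b$. If $\iota(y)\leq 1/m(n,1,\eta)$, Lemma \ref{power} gives $\iota(x)\leq\eta$, and so $f(x)>b$. Hence $\iota(y)$ is bounded below.
\end{proof}

\begin{lem}[{\bf A small central element}]\label{small}
There is a constant $b_*>0$ with the following property. If $f(x)\geq b_*$, then $\Delta_x$ has a normal subgroup $N$ of finite index, with a central element $z\neq 1$, such that every $\Delta_x$-conjugate of $z$ moves $x$ by less than $\epsilon$.
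\end{lem}

\begin{proof}
Let $\eta=2^{-n}\epsilon$, and let $m$ be given by Lemma \ref{power} with $R=n$. Choose $b_*$ so that $f(x)\geq b_*$ implies $\iota(x)<\min\{\epsilon,1/(Jm)\}$.

Let $N$ be a normal nilpotent subgroup of $\Delta_x$ of index at most $J$. In the defining generators of $\Delta_x$, it has coset representatives of length less than $J$, and a finite set of generators of length less than $2J$. All these elements move $x$ by at most $1$.

Take $\gamma\neq 1$ with $d_\gamma(x)=\iota(x)$ and apply Lemma \ref{power} to $\gamma^{[\Delta_x:N]}$. We get $\alpha_0\in N\setminus\{1\}$ with $d_{\alpha_0}\leq\eta$ on $B(x,n)$. As long as $\alpha_i$ is not central in $N$, choose one of the above generators $\beta$ of $N$ with
$$
 \alpha_{i+1}:=\alpha_i^{-1}\beta^{-1}\alpha_i\beta\neq 1 .
$$
Since $d_{\alpha_{i+1}}(y)\leq d_{\alpha_i}(y)+d_{\alpha_i}(\beta y)$, induction gives $d_{\alpha_i}\leq 2^i\eta$ on $B(x,n-i)$. The class of $N$ is at most $n$, so the process stops at a central element $z=\alpha_i$ with $i\leq n-1$. Then $d_z<\epsilon$ on $B(x,1)$. Every conjugate of $z$ in $\Delta_x$ equals $\tau^{-1}z\tau$ for one of the coset representatives $\tau$, and it moves $x$ by $d_z(\tau x)<\epsilon$.
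\end{proof}

\section{Cutting off the cusps and the tubes}\label{cutting}

Call $\gamma\in\Gamma$ {\bf short} if it is hyperbolic and $\min d_\gamma<\epsilon$. For hyperbolic $\gamma$ let $P(\gamma)$ be the union of the lines parallel to an axis of $\gamma$. Note that $P(\gamma^j)=P(\gamma)$ for $j\neq 0$.

Let $\gamma$ be short. By admissibility, $P(\gamma)$ lies within bounded distance of a flat $\Phi$ of dimension $k\leq n-3$. An axis of $\gamma$ is then parallel to a line in $\Phi$, so $P(\gamma)$ contains $\Phi$ and all flats parallel to it. Hence the union of these flats is $C\times\BR^k$ with $C$ compact. Let $c$ be the circumcenter of $C$, and put
$$
 F(\gamma)=\{c\}\times\BR^k .
$$
This flat depends only on the parallel class of $\Phi$. That class consists of the flats at finite Hausdorff distance from $P(\gamma)$. It follows that $F(\beta\gamma\beta^{-1})=\beta F(\gamma)$, and that every element which commutes with a non-trivial power of $\gamma$ preserves $F(\gamma)$.

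Let $\mathcal{F}=\{F(\gamma):\gamma\text{ is short}\}$, and let $\Gamma_F$ be the stabilizer of $F\in\mathcal{F}$ in $\Gamma$.

\begin{lem}\label{sameflat}
Every $\beta\in\Gamma_F\setminus\{1\}$ is hyperbolic. If it is short, then $F(\beta)=F$.
\end{lem}

\begin{proof}
An isometry of Euclidean space without fixed points translates a line. So $\beta$ has an axis in $F$, and $F\subset P(\beta)$. Suppose that $\beta$ is short, and write $F=F(\gamma)$. Then $F$, and with it an axis of $\gamma$, lies within bounded distance of $F(\beta)$. Therefore $F(\beta)\subset P(\gamma)$, which lies within bounded distance of $F$. The two flats are thus parallel, and each is the central flat of their common parallel class.
\end{proof}

For $F\in\mathcal{F}$ put
$$
 f_F(x)=\sum_{\gamma\in\Gamma_F\setminus\{1\}}g\big(d_\gamma(x)\big)\leq f(x).
$$
By Lemma \ref{sameflat}, an element $\gamma$ contributes a non-zero term to at most one of the functions $f_F$. So on a compact subset of $X$ all but finitely many of them vanish.

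\begin{prop}[{\bf The two kinds of thin points}]\label{dichotomy}
If $f(x)\geq b_*$, then one of the following holds.
\begin{enumerate}
\item $f_F(x)=f(x)$ for one $F\in\mathcal{F}$, and $f_{F'}(x)=0$ for all $F'\neq F$.
\item $f_F(x)=0$ for all $F\in\mathcal{F}$, and $x$ is not a critical point of $f$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N$ and $z$ be as in Lemma \ref{small}, and let $z=z_1,\ldots,z_l$ be the conjugates of $z$ in $\Delta_x$. They lie in the center of $N$.

Suppose that $z$ is hyperbolic. Then the $z_j$ are short. They commute with $z$, so they preserve $F=F(z)$, and $F(z_j)=F$ by Lemma \ref{sameflat}. This says that $\Delta_x\subset\Gamma_F$, and (1) follows.

Suppose that $z$ is parabolic. If $\Delta_x$ contained a short element $\gamma$, then $z$ would commute with a non-trivial power of $\gamma$ and preserve $F(\gamma)$, contrary to Lemma \ref{sameflat}. Hence all $f_F$ vanish at $x$. The function $h=\sum_jd_{z_j}$ is convex and $\Delta_x$-invariant. As $z$ is parabolic, there is a non-empty set $\{d_z\leq a\}$ with $a<d_z(x)$. It is invariant under all the $z_j$, so by \eqref{projection} the value of $h$ drops when $x$ is projected to it. Thus there is a non-empty set $C=\{h\leq a'\}$ with $a'<h(x)$.

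Let $y=\pi_Cx$. By \eqref{projection}, $d_\gamma(y)\leq d_\gamma(x)$ for all $\gamma\in\Delta_x$. Since $h(y)<h(x)$, the inequality is strict for some $z_j$. By convexity, the derivative of $d_\gamma$ at $x$ in the direction of $y$ is non-positive for all $\gamma\in\Delta_x\setminus\{1\}$, and negative for this $z_j$. As $d_{z_j}(x)<\epsilon$, the derivative of $f$ in that direction is positive.
\end{proof}

Consequently $\{f\geq b_*\}\subset X$ is a locally finite disjoint union of closed sets, namely the sets $\{f_F\geq b_*\}$ and the set of points of the second kind.

\subsection{Cusps}
For $b>b_*$ let $Z(b)\subset M$ be the image of the set of points of the second kind at which $f\geq b$. The union of the sets $Z(b)$ is open in $M$, and on it $f$ is a proper submersion to $(b_*,\infty)$. Hence
\begin{equation}\label{cusp}
 Z(b)\cong\partial Z(b)\times[b,\infty),
\end{equation}
with $f$ as the second coordinate. The closed manifold $\partial Z(b)$ may be empty or disconnected.

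\subsection{Tubes}
Let $F\in\mathcal{F}$. Choose an affine subspace $F_0\subset F$ on which $\Gamma_F$ acts cocompactly, and make these choices $\Gamma$-equivariantly. The quotient $\Gamma_F\backslash F_0$ is a closed flat manifold of dimension between $1$ and $n-3$. Let $r$ be the distance to $F_0$. By convexity and \eqref{projection}, each $d_\gamma$ with $\gamma\in\Gamma_F$ is non-decreasing along the rays normal to $F_0$. So $f_F$ is non-increasing along these rays, and in particular it is bounded.

By Proposition \ref{dichotomy}, the quotient $\Gamma_F\backslash\{f_F\geq b_*\}$ embeds in $M$ as a closed subset on which $f=f_F$. Since $f$ is proper, this subset is compact.

Define constants
$$
 b_0=b_*+1,\qquad b_{i+1}=b_i^++2\quad(0\leq i\leq 4).
$$
Call $F$ {\bf deep} if $f_F>b_5$ everywhere on $F_0$. For deep $F$ and $0\leq i\leq 5$ put
$$
 D_F(b_i)=\Gamma_F\backslash\{f_F+e^{-r}\geq b_i\}\ \subset\ \Gamma_F\backslash\{f_F\geq b_*\}\ \subset\ M .
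$$
Along a normal ray the function $f_F+e^{-r}$ starts above $b_i$ and has negative derivative. By compactness it eventually falls below $b_i$. So $\partial D_F(b_i)$ is a smooth radial graph. The set $D_F(b_i)$ is diffeomorphic to the normal disc bundle of $\Gamma_F\backslash F_0$, and $\nabla r$ is transverse to its boundary and points outward.

\begin{defn}
A {\bf model tube} is a smooth $n$-manifold diffeomorphic to the disc bundle of a vector bundle of rank at least $3$ over a closed connected flat manifold of positive dimension.
\end{defn}

\subsection{The compact pieces}
For $0\leq i\leq 5$ let
$$
 T_i=M\setminus\inte\Big(Z(b_i)\cup\bigcup_{F\text{ deep}}D_F(b_i)\Big).
$$
Every component of $M\setminus T_0$ lies in $Z(b_0)$ or in some $D_F(b_0)$. Accordingly, a set $W\subset M\setminus T_0$ is the disjoint union of its {\bf cusp part} $W^c$ and its {\bf tube part} $W^t$. The functions $r$ descend to a function on $(M\setminus T_0)^t$. We denote it by $r$ as well, and extend it by zero to the rest of $M$.

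\begin{prop}\label{pieces}
The $T_i$ are compact $n$-dimensional submanifolds with smooth (possibly empty) boundary, and they have the following properties.
\begin{enumerate}
\item The injectivity radius of $M$ on $T_5$ is at least a constant $i_0>0$.
\item The closed $1$-neighborhood of $T_i$ lies in $\inte T_{i+1}$, for $i\leq 4$.
\item For $1\leq i<j\leq 5$ the cobordism $(T_j\setminus\inte T_i)^c$ is a product, and $(M\setminus\inte T_i)^c\cong(\partial T_i)^c\times[0,\infty)$.
\item For $i\geq 1$ the set $(M\setminus\inte T_i)^t$ is a finite disjoint union of model tubes. Along their boundaries $\nabla r$ points strictly into $T_i$.
\item $r\geq 1$ on $(T_4\setminus T_0)^t$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $x$ be a lift of a point of $T_5$. We may assume that $f(x)>b_5$. Then $f(x)=f_F(x)$ for some $F$ which is not deep, and $\iota(x)=d_\gamma(x)$ for some $\gamma\in\Gamma_F\setminus\{1\}$. By Bieberbach's theorems there is an integer $a=a(n)\geq 1$ such that $\gamma^a$ acts on $F_0$ as a translation. By \eqref{projection} its length is at most $a\iota(x)$. So $f_F\geq g(a\iota(x))$ everywhere on $F_0$. As $F$ is not deep, $g(a\iota(x))\leq b_5$, which bounds $\iota(x)$ from below. It also follows that the closed sets $T_i$ are compact.

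(2) We have $T_i\subset\inte T_{i+1}$, and $f\leq b_i$ on $\partial T_i$. A point outside $T_i$ within distance $1$ of $T_i$ is within distance $1$ of $\partial T_i$. By Corollary \ref{plus} it satisfies $f\leq b_{i+1}-2$. On the other hand $f\geq b_{i+1}-1$ outside $\inte T_{i+1}$.

Statement (3) follows from \eqref{cusp}. Statement (4) was shown above; the number of tubes is finite because they form a locally finite family and each meets the compact set $T_i$. Finally, the cores $\Gamma_F\backslash F_0$ of the deep tubes lie outside $T_5$, so (5) follows from (2).
\end{proof}

\section{Smoothing an approximate isometry}\label{smoothing}

We need a local form of the center of mass construction, with control of the derivative. Put $\theta=1/100$.

\begin{lem}\label{mollify}
Given $n$ and $i_0>0$, the following holds for all sufficiently small $s>0$. Let $M$ and $M'$ be $n$-manifolds with $-1\leq K\leq 0$, let $U\subset M$ be open, and let $\sigma:U\to M'$ be a Borel map. Assume that
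\begin{itemize}
\item the injectivity radius is at least $i_0$ on $U$ and on $\sigma(U)$;
\item $|d(\sigma z,\sigma w)-d(z,w)|\leq 3s^2$ whenever $z,w\in U$ and $d(z,w)\leq 10s$.
\end{itemize}
Then there is a smooth map $\phi$ from $\{x: B(x,10s)\subset U\}$ to $M'$ such that, for every $x$ in its domain, some linear isometry $L:T_xM\to T_{\phi(x)}M'$ satisfies
\begin{align}
 &\|d\phi_x-L\|\leq\theta,\label{C1}\\
 &d\big(\sigma(\exp_x\xi),\exp_{\phi(x)}L\xi\big)\leq\theta s\qquad\text{for }|\xi|\leq s.\label{C0}
\end{align}
In particular $d(\sigma x,\phi x)\leq\theta s$.
\end{lem}

\begin{proof}
The error terms below depend only on $n$ and $i_0$, as $s\to 0$. We use the standard comparison estimates at scale $O(s)$. An exponential map changes distances and volumes by a factor $1+O(s^2)$, and the Hessian of $\frac12d(\cdot,p)^2$ is $\mathrm{Id}+O(s^2)$.

Fix a smooth function $\psi\geq 0$ on $[0,\infty)$ which is positive at $0$ and vanishes on $[1/2,\infty)$. Put $\kappa(x,z)=\psi(d(x,z)^2/s^2)$. Let $\phi(x)$ be the point $y\in M'$ which minimizes
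$$
 \int\kappa(x,z)\,d(y,\sigma z)^2\,dz .
$$
The points $\sigma z$ which matter lie within $1.1s$ of $\sigma x$. So every minimizer lies in the interior of the convex ball $B(\sigma x,3s)$, on which the Hessian of the integral is positive definite. The minimizer $y=\phi(x)$ is therefore unique, and it satisfies
\begin{equation}\label{mass}
 \int\kappa(x,z)\exp_y^{-1}(\sigma z)\,dz=0 .
\end{equation}
By the implicit function theorem $\phi$ is smooth.

Write $z=\exp_x(su)$ with $|u|\leq 1$. The map $u\mapsto s^{-1}\exp_y^{-1}(\sigma z)$ is bounded, and it changes Euclidean distances by at most $O(s)$. By the Arzel\`a--Ascoli argument it is uniformly within $o(1)$ of an affine isometry $u\mapsto Lu+\zeta$. The weight $\psi(|u|^2)$ is radial, so \eqref{mass} gives $\zeta=o(1)$. This proves \eqref{C0}.

Now differentiate \eqref{mass} covariantly along a unit vector $\xi\in T_xM$. If $H_z$ denotes the Hessian of $\frac12d(\cdot,\sigma z)^2$ at $y$, we get
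$$
 \int\kappa(x,z)\,H_z(d\phi_x\xi)\,dz=\int\partial_\xi\kappa(x,z)\,\exp_y^{-1}(\sigma z)\,dz .
$$
Here $\partial_\xi\kappa=-2s^{-1}\psi'(|u|^2)\langle u,\xi\rangle$. Let $I=\int\psi(|u|^2)\,du$. After division by $s^n$, the left side is $(I\cdot\mathrm{Id}+o(1))\,d\phi_x\xi$. The right side is
$$
 -\int 2\psi'(|u|^2)\langle u,\xi\rangle\,Lu\,du+o(1)=I\cdot L\xi+o(1),
$$
by integration by parts. This proves \eqref{C1}.
\end{proof}

\section{Attaching collars and tubes}\label{attaching}

We write $\partial_-W$ and $\partial_+W$ for the two ends of a compact smooth cobordism $W$. We call $W$ a {\bf product} if $(W,\partial_-W)$ is diffeomorphic to $(\partial_-W\times[0,1],\partial_-W\times\{0\})$. The first lemma holds in every dimension.

\begin{lem}[{\bf Interlaced collars}]\label{swindle}
Let $W_1,W_2,W_3$ be compact smooth cobordisms with $\partial_+W_1=\partial_-W_2$ and $\partial_+W_2=\partial_-W_3$. If $W_1\cup W_2$ and $W_2\cup W_3$ are products, then
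$$
 W_1\cup\big(\partial_+W_1\times[0,\infty)\big)\cong\partial_-W_1\times[0,\infty)
$$
by a diffeomorphism which is the identity on $\partial_-W_1$.
\end{lem}

\begin{proof}
Regard cobordisms, up to diffeomorphism relative to the boundary, as the morphisms of a category, composed from left to right. A product is the mapping cylinder of a diffeomorphism, so it is invertible. Since $W_1W_2$ and $W_2W_3$ are invertible, $W_2$ has a left and a right inverse. Hence $W_2$ is invertible, and so is $W_1$. Let $V$ be the inverse of $W_1$. The two manifolds in the statement are obtained by grouping the same infinite union in two ways:
$$
 W_1(VW_1)(VW_1)\cdots=(W_1V)(W_1V)\cdots .\qedhere
$$
\end{proof}

A {\bf filling} of a closed manifold $E$ is a model tube $D$ together with a diffeomorphism $h:E\to\partial D$. Two fillings $(D,h)$ and $(D',h')$ are {\bf equivalent} if $h'h^{-1}$ extends to a diffeomorphism $D\to D'$. Equivalent fillings of a boundary component of a manifold give diffeomorphic results. To count fillings we quote three facts.

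\begin{itemize}
\item[(T1)] Each of the two $S^2$-bundles over the circle has finitely many isotopy classes of diffeomorphisms (Gluck \cite{Gl}, Kim and Raymond \cite{KR}; smooth and topological isotopy classes agree in dimension three by Cerf \cite{Ce}).
\item[(T2)] Consider a homotopy equivalence between compact aspherical manifolds of dimension at least $5$ with virtually abelian fundamental group. If it restricts to a homeomorphism of the boundaries, then it is homotopic to a homeomorphism relative to the boundary. This is the rigidity theorem of Farrell--Hsiang and Farrell--Jones \cite{FH, FJ}. In this relative form, and for any orientation character, it is the usual consequence of the surgery exact sequence and the $K$- and $L$-theoretic isomorphisms in \cite{BL}.
\item[(T3)] Let $D$ be a compact smooth manifold of dimension at least $5$. The smooth structures on $D$ which agree with the given one near $\partial D$ are classified, up to isotopy relative to $\partial D$, by $[D/\partial D,\Top/O]$. All homotopy groups of $\Top/O$ are finite (Kirby and Siebenmann \cite[Essays IV and V]{KS}).
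\end{itemize}

\begin{lem}[{\bf Boundedly many fillings}]\label{fillings}
For $n\geq 4$ there is $q=q(n)$ such that every closed $(n-1)$-manifold $E$ has at most $q$ fillings, up to equivalence.
\end{lem}

\begin{proof}
For $n=4$ there are two model tubes, the two $D^3$-bundles over the circle. The class of $(D,h)$ depends only on $D$ and on the isotopy class of $h$. So (T1) gives the result.

Let $n\geq 5$. Fix one filling $D$, identify $E$ with $\partial D$, and let $(D',h')$ be another. The fibers of the sphere bundles $\partial D$ and $\partial D'$ are simply connected, so $\pi_1(E)$ maps isomorphically to $\pi_1(D)$ and to $\pi_1(D')$. Both tubes are aspherical, and therefore $h'$ extends to a homotopy equivalence $D\to D'$. By (T2) it extends to a homeomorphism. After adding collars we may assume that this is a diffeomorphism near the boundary.

Pull the smooth structure of $D'$ back to $D$. By (T3) we obtain an element of $[D/\partial D,\Top/O]$, and fillings which give the same element are equivalent. The Thom space $D/\partial D$ has a cell structure with a base point and one cell for each cell of the flat base manifold. There are finitely many possible bases, and the groups $\pi_j(\Top/O)$ are finite. So the cardinality of $[D/\partial D,\Top/O]$ is bounded in terms of $n$.
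\end{proof}

\section{The proof of Theorem \ref{main}}\label{proof}

Let $i_0$ be the constant of Proposition \ref{pieces}. Fix a constant $s<\min\{1,i_0\}/1000$ for which Lemma \ref{mollify} holds, and put $\rho=s^2$.

\subsection{The code of a manifold}
Let $\vol(M)\leq v$, and choose a maximal $\rho$-separated subset $\{x_1,\ldots,x_\nu\}$ of $T_4$. The open balls of radius $\rho/2$ about these points are embedded and disjoint, and each has at least the Euclidean volume. So $\nu\leq C_1v$ for a constant $C_1$. The {\bf code} of $M$ consists of $\nu$ and the following data.
\begin{itemize}
\item[(a)] The list of pairs $(j,k)$ with $d(x_j,x_k)<20s$, and for each of them the integer $\lfloor d(x_j,x_k)/\rho\rfloor$.
\item[(b)] For each $j$ and $0\leq i\leq 3$, the integer $\lfloor\min\{d(x_j,T_i),1\}/\rho\rfloor$.
\item[(c)] For each $j$, whether $x_j$ lies in $T_0$, in $(M\setminus T_0)^c$, or in $(M\setminus T_0)^t$.
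\item[(d)] For each listed pair, the integer $\lfloor(r(x_k)-r(x_j))/\rho\rfloor$ if $|r(x_k)-r(x_j)|\leq 1$, and a blank otherwise.
\end{itemize}
Each index occurs in boundedly many listed pairs, and each recorded integer has boundedly many possible values. For given $\nu$ there are therefore at most $(C_2\nu)^{C_2\nu}$ codes. Altogether there are at most $v^{C_3v}$ codes when $v\geq 2$. Here $C_2$ and $C_3$ are constants.

Each component of $(M\setminus T_0)^t$ contains a point of $\partial T_1$, and by Proposition \ref{pieces}(2) it contains the nearest point of the net. So $(\partial T_1)^t$ has at most $\nu$ components. In view of Lemma \ref{fillings}, the following proposition shows that each code accounts for at most $q^{C_1v}$ diffeomorphism types. It thus implies Theorem \ref{main}.

\begin{prop}\label{samecode}
If $M$ and $M'$ have the same code, then $M'$ is diffeomorphic to a manifold obtained from $T_1\subset M$ by attaching the open collar $(\partial T_1)^c\times[0,\infty)$ and filling each component of $(\partial T_1)^t$.
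\end{prop}

The rest of this section proves Proposition \ref{samecode}. Objects which belong to $M'$ carry a prime.

\subsection{Embedding the thick part}
For $z\in T_4$ let $x_j$ be the nearest point of the net, with the least index in case of a tie, and put $\sigma(z)=x_j'$. Note that $d(z,x_j)<\rho$. By (a),
\begin{equation}\label{rough}
 |d(\sigma z,\sigma w)-d(z,w)|\leq 3\rho
 \quad\text{if }\min\{d(z,w),d(\sigma z,\sigma w)\}\leq 10s .
\end{equation}
Apply Lemma \ref{mollify} with $U=\inte T_4$. The resulting map $\phi$ is defined on the $\frac12$-neighborhood of $T_3$. Let $\Omega$ be the open $\frac14$-neighborhood of $T_3$.

\begin{clm}\label{embedding}
The map $\phi$ is a diffeomorphism from $\Omega$ onto an open subset of $M'$. The submanifolds $S_1=\phi(T_1)$ and $S_3=\phi(T_3)$ satisfy
$$
 T_0'\subset S_1\subset T_2'\subset S_3\subset T_4',
$$
each set lying in the interior of the next. Moreover, $\phi$ maps the cusp part and the tube part of $T_3\setminus\inte T_1$ onto the corresponding parts of $S_3\setminus\inte S_1$.
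\end{clm}

\begin{proof}
By \eqref{C1}, $\phi$ is a local diffeomorphism which multiplies lengths by a factor between $1-\theta$ and $1+\theta$. Let $x\in\Omega$. The geodesics of length $3s$ from $\phi(x)$ lift to paths from $x$ of length less than $4s$. These lifts define a continuous map $\tau:B(\phi x,3s)\to B(x,4s)$ with $\phi\tau=\mathrm{id}$ and $\tau(\phi x)=x$. The subset of $B(x,2s)$ on which $\tau\phi=\mathrm{id}$ is open, closed and non-empty. Hence
\begin{equation}\label{local}
 \phi\text{ is injective on }B(x,2s),\qquad B(\phi x,3s)\subset\phi\big(B(x,4s)\big).
\end{equation}
If $\phi(x)=\phi(w)$ with $x,w\in\Omega$, then $d(\sigma x,\sigma w)\leq 2\theta s$. So $d(x,w)<2s$ by \eqref{rough}, and $x=w$.

Let $x\in\Omega$ and $i\leq 3$. By (b) and \eqref{C0},
\begin{equation}\label{levels}
 \big|\min\{d(x,T_i),1\}-\min\{d(\phi x,T_i'),1\}\big|\leq 2\rho+\theta s\leq s .
\end{equation}
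With Proposition \ref{pieces}(2) this gives $\phi(T_i)\subset\inte T_{i+1}'$. Conversely, let $y\in T_i'$ with $i\leq 2$, and let $x_j'$ be within $\rho$ of $y$. By (b), $d(x_j,T_i)\leq 2\rho$. Since $\sigma(x_j)=x_j'$, we have $y\in B(\phi x_j,3s)$. By \eqref{local}, $y\in\phi(B(x_j,4s))\subset\phi(\inte T_{i+1})$. This proves the inclusions.

Finally let $x\in T_3\setminus\inte T_1$ and $\sigma(x)=x_j'$. Then $d(x,T_0)>1$, and $d(\phi x,T_0')\geq 1-s$ by \eqref{levels}. So $x$ and $x_j$ lie in the same component of $M\setminus T_0$, while $\phi(x)$ and $x_j'$ lie in the same component of $M'\setminus T_0'$. The last assertion now follows from (c).
\end{proof}

Consider the following cobordisms in $M'$:
$$
 W_1=T_2'\setminus\inte S_1,\qquad W_2=S_3\setminus\inte T_2',\qquad W_3=T_4'\setminus\inte S_3 .
$$
We have $M'\setminus\inte S_1=W_1\cup(M'\setminus\inte T_2')$. It remains to identify the cusp part and the tube part of this set.

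\subsection{The cusp part}
By Claim \ref{embedding},
$$
 W_1^c\cup W_2^c=\phi\big((T_3\setminus\inte T_1)^c\big),\qquad
 W_2^c\cup W_3^c=(T_4'\setminus\inte T_2')^c .
$$
By Proposition \ref{pieces}(3), applied to $M$ and to $M'$, both are products, and $(M'\setminus\inte T_2')^c$ is an open collar. Lemma \ref{swindle} gives
\begin{equation}\label{cuspdone}
 (M'\setminus\inte S_1)^c\cong(\partial S_1)^c\times[0,\infty)
\end{equation}
relative to the boundary.

\subsection{The tube part}
Here we use part (d) of the code.

\begin{clm}\label{acute}
At every $x\in(T_3\setminus\inte T_1)^t$ we have $dr'\big(d\phi_x(\nabla r)\big)\geq\frac12$.
\end{clm}

\begin{proof}
The balls of radius $\frac12$ about $x$ and about $\phi(x)$ lie in the tube parts of $M\setminus T_0$ and $M'\setminus T_0'$. By Proposition \ref{pieces}(5), the functions $r$ and $r'$ are at least $\frac12$ on these balls. They are smooth there, with gradient of length $1$.

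Put $\xi=\nabla r(x)$ and $w=\exp_x(s\xi)$, so that $r(w)-r(x)=s$. Let $\sigma(x)=x_j'$ and $\sigma(w)=x_k'$. The pair $(j,k)$ is listed, and $r(x_k)-r(x_j)$ is within $2\rho$ of $s$. By (d),
$$
 r'(\sigma w)-r'(\sigma x)\geq s-3\rho .
$$
Let $L$ be the linear isometry of Lemma \ref{mollify} at $x$. Applying \eqref{C0} to the vectors $0$ and $s\xi$ we obtain
$$
 r'\big(\exp_{\phi(x)}(sL\xi)\big)-r'(\phi x)\geq s-3\rho-2\theta s .
$$
By \eqref{hessian}, the left side is at most $s\,dr'(L\xi)+2s^2$. Hence $dr'(L\xi)\geq 1-2\theta-5s$. By \eqref{C1}, $dr'(d\phi_x\xi)\geq 1-3\theta-5s\geq\frac12$.
\end{proof}

The boundary of the compact manifold $W_1^t$ is the disjoint union of $(\partial T_2')^t$ and $(\partial S_1)^t$. Choose a smooth function $\chi:W_1^t\to[0,1]$ which is $0$ near the former and $1$ near the latter. Consider the vector field
$$
 Y=\chi\cdot\phi_*(\nabla r)+(1-\chi)\cdot\nabla r'
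$$
on $W_1^t$. By Proposition \ref{pieces}(4), applied to $M'$ and to $M$, it points strictly into $W_1^t$ along $(\partial T_2')^t$ and strictly out of $W_1^t$ along $(\partial S_1)^t$. By Claim \ref{acute}, $dr'(Y)\geq\frac12$ everywhere. Since $r'$ is bounded on $W_1^t$, every trajectory of $Y$ runs from $(\partial T_2')^t$ to $(\partial S_1)^t$ in finite time. So $W_1^t$ is a product.

The set $(M'\setminus\inte S_1)^t$ is therefore obtained from the model tubes which make up $(M'\setminus\inte T_2')^t$ by adding collars. It is again a disjoint union of model tubes. The boundary of a model tube is connected, so there is one tube for each component of $(\partial S_1)^t$. Together with \eqref{cuspdone} and the diffeomorphism $\phi:T_1\to S_1$, this proves Proposition \ref{samecode}, and with it Theorem \ref{main}. \qed

\section{Complements}

\subsection{Codimension three is needed}\label{sharp}
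By Thurston's Dehn filling theorem \cite{Th} there are closed hyperbolic $3$-manifolds $N_1,N_2,\ldots$ of bounded volume with pairwise non-isomorphic fundamental groups. Let $Q$ be a flat $(n-3)$-torus without closed geodesics of length $<\delta$. The $n$-manifolds $N_j\times Q$ have $-1\leq K\leq 0$ and bounded volume. A closed geodesic of length $<\delta$ in $N_j\times Q$ projects to a point of $Q$. So the lines parallel to one of its lifts fill a flat of dimension $n-2$. The quotient of $\pi_1(N_j\times Q)$ by its center is $\pi_1(N_j)$, so no two of these manifolds are homotopy equivalent. Thus $n-3$ cannot be replaced by $n-2$ in Definition \ref{admissible}, for any $n\geq 4$.

\subsection{Only the volume of the thick part matters}
The bound on the volume was used only to estimate the number $\nu$ of points in the net. The balls of radius $\rho/2$ about these points lie in $\{\iota\geq i_0\}$. Hence Theorem \ref{main} remains true for all $\delta$-admissible manifolds in which the set $\{\iota\geq i_0\}$ has volume at most $v$.

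\end{document}
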